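\documentclass[12pt]{article}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\PBr}{\mathrm{PBr}}
\newcommand{\Cb}{\mathrm{Cb}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Ent}{\mathrm{Ent}}
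\newcommand{\red}{\mathrm{red}}
\newcommand{\eqdf}{\stackrel{\mathrm{def}}{=}}

\title{Strongly convergent unitary representations of braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\footnotesize We show that every braid group has a sequence of unitary
representations with finite image that converges strongly to the regular
representation. All right-angled Artin groups are subgroups of braid groups,
so this extends a theorem of Magee and Thomas. The case of four strands answers
a question of Gao, Kunnawalkam Elayavalli and Mj. We reach the same conclusion
for the Artin groups of all classical spherical types, the mapping class groups
of punctured spheres and of the closed surface of genus two, and the groups of
supersolvable arrangements.

The main ingredient is combinatorial. We construct quotients of a free group
that are compatible with all basis-conjugating automorphisms, embed virtually in
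products of free groups, and have Cayley graphs whose finite subgraphs are all
close to being forests.

\tableofcontents\par}
\end{abstract}

\section{Introduction}

Let $G$ be a countable group and let $\lambda_G$ be its left regular
representation. Unitary representations $\rho_i:G\to\U(d_i)$ \emph{converge
strongly} to $\lambda_G$ if the operator norms satisfy
\[
\lim_{i\to\infty}\|\rho_i(z)\|=\|\lambda_G(z)\|\qquad\text{for all }z\in\C[G].
\]
As in \cite{GKMP}, we call $G$ \emph{purely finite field} (PFF) if there is such
a sequence in which every $\rho_i$ has finite image and the normalized trace of
$\rho_i(g)$ tends to zero for each $g\neq1$. Write $\Br_n$ for the braid group on
$n$ strands and $\PBr_n$ for the pure braid group.

\begin{thm}\label{thm:braid}
For every $n$, the braid group $\Br_n$ is PFF. In particular, it has a sequence
of finite dimensional unitary representations that converges strongly to the
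regular representation.
\end{thm}

Magee and Thomas \cite[Thm.~1.1]{MT} constructed strongly convergent unitary
representations of right-angled Artin groups (RAAGs). Gao, Kunnawalkam
Elayavalli, Manzoor and Patchell \cite{GKMP} showed that the images can be taken
finite. Every RAAG embeds in a pure braid group by Kim and Koberda \cite{KK}, so
Theorem~\ref{thm:braid} contains both results, and it gives a new proof of them.
Braid groups on at least four strands are not virtually special \cite{WY}, and
the theorem is new already for $n=4$: whether $\PBr_4$ is PFF is asked by Gao,
Kunnawalkam Elayavalli and Mj \cite[\S1]{GKM}.

We obtain Theorem~\ref{thm:braid} by induction from a permanence result. Recall
that a group is \emph{exact} if its reduced $C^*$-algebra is exact.

\begin{thm}\label{thm:extension}
Let $W=\langle x_1\rangle*\cdots*\langle x_n\rangle$, where $n\geq2$ and each
$x_i$ has order $2$ or $\infty$. Let $G$ be a countable group containing $W$ as a
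normal subgroup, and suppose that $gx_ig^{-1}$ is conjugate to $x_i$ in $W$ for
all $g\in G$ and all $i$. If $G/W$ is exact and PFF, then so is $G$.
\end{thm}

For example, $\F_n\rtimes\F_m$ is PFF whenever $\F_m$ acts by basis-conjugating
automorphisms. If all the $x_i$ are involutions, then the condition on the action
always holds on a subgroup of finite index, and so it can be dropped.

\begin{cor}\label{cor:types}
The following groups are PFF.
\begin{enumerate}
\item\label{it:mcg} The mapping class groups of punctured spheres and of the
closed orientable surface of genus two, and $\Aut(\F_2)$.
\item\label{it:arr} The fundamental group of the complement of a supersolvable
(fiber-type) complex hyperplane arrangement.
\item\label{it:artin} The Artin groups of spherical types $A_n$, $B_n$, $D_n$,
$H_3$, $I_2(m)$, and of affine types $\widetilde A_n$, $\widetilde B_n$,
$\widetilde C_n$.
\end{enumerate}
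\end{cor}

In particular the reduced $C^*$-algebras of all these groups are matricial field.
By the argument of \cite[Rmk.~8.6]{HT}, the semigroup
$\mathrm{Ext}(C^*_\red(\Br_n))$ is not a group when $n\geq3$.

\begin{rem}
For large $n$, the representations in Theorem~\ref{thm:braid} cannot be taken to
be permutation representations restricted to the vectors of sum zero. Indeed
$\Br_9$ contains $\F_2\times\F_2\times\F_2$, and Magee \cite[\S2.3]{Magee} proved
that this group has no strongly convergent sequence of that kind.
\end{rem}

The closest earlier results are the following.
\begin{itemize}
\item Free groups have strongly convergent representations by Haagerup and
Thorbj\o rnsen \cite{HT}, and they are PFF by Bordenave and Collins \cite{BC}.
Louder and Magee \cite{LM} extended the latter result to limit groups.
\item RAAGs are treated by random matrices in \cite{MT} and \cite{CGvH}. The paper
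\cite{GKMP} covers doubles along separable subgroups and graph products of exact
PFF groups.
\item The paper \cite{GKM} covers semidirect products with a finitely generated
residually finite amenable normal subgroup, certain wreath products, and some
free-by-cyclic groups, among them one subgroup $\F_3\rtimes\Z$ of $\PBr_4$.
\item Linearity alone is not enough: $\mathrm{SL}_4(\Z)$ has no strongly
convergent sequence of finite dimensional unitary representations, by Magee and
de la Salle \cite{MdlS}.
\end{itemize}

The statement one would most like to have is the following. We do not prove it,
since our constructions depend on covering spaces of genus zero.

\begin{problem}
Is the mapping class group of every surface of finite type PFF?
\end{problem}

The spherical types $E_6,E_7,E_8,F_4,H_4$ also remain open, as does the question
from \cite{GKM} about free-by-free groups with arbitrary action.

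\subsection{The approximating groups}\label{subsec:model}

A \emph{marked group} is a free product $W=*_{x\in X}\langle x\rangle$ together
with the finite set $X$ of its \emph{letters}, each of which has order $2$ or
$\infty$. Let $\Cb(W)$ be the group of automorphisms of $W$ that send each letter
to a conjugate of itself, and let $\Ad:W\to\Cb(W)$ be the action by conjugation.
Let $\CC$ be the class of countable groups that are exact and PFF.

\begin{defn}
A subgroup $N\leq W$ is \emph{admissible} if $N=\ker(\phi\circ\Ad)$ for some
homomorphism $\phi:\Cb(W)\to\Lambda$ with $\Lambda\in\CC$.
\end{defn}

Admissible subgroups are normal. The basic example comes from Nielsen's theorem
that an automorphism of $\F_2$ acting trivially on the abelianization is inner
\cite[Prop.~I.4.5]{LS}. It gives $\Cb(\F_2)\cong\F_2$, so the trivial subgroup of
$\F_2$ is admissible. We get further examples by killing letters and by passing to
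suitable subgroups of finite index. For free $W$, all the groups $\Lambda$ that we
use are virtually products of free groups. Most of the paper is devoted to the
following result.

\begin{thm}\label{thm:sparse}
Let $W$ be a marked group with at least two letters, let $\e>0$ and let
$\ell\geq2$. There is an admissible subgroup $N\leq W$, containing no non-trivial
element of length at most $\ell$, such that every finite subgraph $A$ of the
Cayley graph of $W/N$ satisfies
\[
|E(A)|\leq(1+\e)|V(A)|.
\]
\end{thm}

\subsection{Overview of the proof}

A random representation of $W$ has no reason to extend to a group $G$ in which
$W$ is normal. We therefore introduce randomness only at the end, through
\cite{BC}, after approximating $G$ by groups $\Lambda\times G/W$ that are already
known to be PFF. Approximation by simpler groups is also the plan of
\cite{LM,GKMP,GKM}. The passage from $W$ to $G$ uses exactness in the same way as
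\cite[Prop.~2.3]{GKM}. What has to be shown is that the norms in
$\lambda_{W/N}$ converge to those in $\lambda_W$ along some sequence of admissible
$N$.

The source of admissible subgroups is a class of labelled graphs that we call
\emph{cacti}. For the fundamental group of a punctured plane, they describe covers
of genus zero. Towers of genus zero covers go back to Anderson and Ihara
\cite{AI}. Wu and Ye \cite{WY} used them to prove that pure braid groups are
residually finite rationally solvable, and Lemma~\ref{lem:odd} is a combinatorial
form of their curve lifting theorem.

These covers detect any given element of $W$. That does not give convergence of
norms, as the example of finite quotients shows. One needs control of $W/N$ at all
scales at once, although each of the maps to $\F_2$ from which $N$ is built sees
only two letters. Theorem~\ref{thm:sparse} provides this control, and its proof
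has two parts.

Proposition~\ref{prop:key} concerns finite graphs whose edges are labelled by
elements of the factors of a free product. It says that if all closed paths lie in
a suitable admissible subgroup, then the degree is at most a constant times the
logarithm of the number of labels. The proof is an entropy increment argument, of
a type familiar from the regularity lemma (see e.g.\ \cite{Tao}). After
contracting the edges of some of the factors, the distribution of labels at a
vertex hardly changes along the remaining edges. Three factors then produce an
almost invariant measure for a free group, which is impossible.

In the second part we start from a subgraph of average degree slightly more than
$2$. By passing to a cactus adapted to it, we manufacture a graph of degree about
$D$ that uses only $D^{O(1)}$ labels. For large $D$ this contradicts
Proposition~\ref{prop:key}.

Finally, a theorem of Nash-Williams turns Theorem~\ref{thm:sparse} into a family
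of forests, each edge lying in almost all of them. On a forest the norm is bounded
by the norm in $\lambda_W$. Sparsity and random forests are used in a related way,
to obtain property A, by Zhao and Dong \cite{ZD}.

We run the whole argument twice. The first run treats free $W$ and gives
Theorem~\ref{thm:braid}. It also shows that $\Aut(\F_2)\in\CC$, which is the input
needed to allow involutions in the second run.

\subsection{Notation}

For a marked group we put $S\eqdf X\cup X^{-1}$. The Cayley graph of $W$ with
respect to $S$ is a tree. We identify an element $w$ with its reduced word, of
length $|w|$. Groups act on graphs on the right, and
$[a,b]\eqdf aba^{-1}b^{-1}$. The number of vertices of a graph $A$ is $|A|$.
Logarithms are natural.

\section{Group theoretic framework}

We use the following known facts.

\begin{fact}\label{fact:class}
The class $\CC$ contains all finite groups and all finitely generated free
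groups. It is closed under passing to subgroups, to finite index supergroups, and
to finite direct products. An extension of an exact group by an exact group is
exact.
\end{fact}

Non-abelian free groups are PFF by \cite{BC}; for $\Z$ one uses its finite
quotients. Supergroups are handled by induced representations and products by
tensor products; see \cite[Lemma~7.1]{LM} and \cite[\S2]{GKMP}. For exactness see
\cite{KW} and \cite[Ch.~5]{BO}.

\subsection{Labelled graphs and cacti}

Fix a marked group $W$. A \emph{labelled graph} is a finite set of vertices with a
partially defined map $v\mapsto vs$ for each $s\in S$, such that $(vs)s^{-1}=v$
whenever $vs$ is defined. These are the folded graphs of Stallings \cite{St},
adapted to allow involutions.

If $vs$ is defined, then $(v,s)$ is a \emph{dart}, with reverse $(vs,s^{-1})$. An
\emph{edge} is a dart together with its reverse. If $s$ has order two and $vs=v$,
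then the dart is its own reverse and we call the edge a \emph{half-loop}. A
\emph{cycle} is an embedded circle or a half-loop. A path is determined by its
first vertex and its label, which is a word in $S$. The path is reduced exactly
when the label is. A \emph{morphism} is a map $f$ on vertices with $f(vs)=f(v)s$
whenever $vs$ is defined. A labelled graph is \emph{complete} if every $vs$ is
defined, that is, if it is a finite $W$-set.

For a connected labelled graph $C$ with base vertex $v$, the labels of the closed
paths at $v$ form a subgroup $\pi_1(C,v)\leq W$. A spanning tree exhibits it as a
free product of cyclic groups, one for each edge outside the tree. The factor has
order two for a half-loop and is infinite otherwise.

\begin{defn}
A \emph{cactus} is a connected labelled graph in which each cycle uses only one
letter.
\end{defn}

The edges carrying a given letter form disjoint paths and cycles. So in a cactus
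every edge lies on at most one cycle, and a spanning tree omits exactly one edge
from each cycle. The generator of $\pi_1(C,v)$ given by a cycle of length $m$ with
letter $x$ has the form $px^mp^{-1}$. We take these generators as letters, which
makes $\pi_1(C,v)$ a marked group. A marked group obtained in this way, from any
cactus, base vertex and spanning tree, is a \emph{cactus subgroup} of $W$. Note
that a connected subgraph of a cactus is a cactus.

\begin{lem}\label{lem:complete}
Every cactus is contained in a complete cactus with the same vertices.
\end{lem}

\begin{proof}
We follow M.~Hall's completion. For a letter $x$ of order two, add a half-loop
wherever $vx$ is undefined. For a letter $x$ of infinite order, consider a maximal
path of $x$-edges that is not part of a cycle; it may be a single vertex. Its
edges lie on no cycle, so it is the only embedded path between its endpoints.
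Adding an $x$-edge from its last vertex to its first therefore creates exactly one
cycle, and this cycle uses only $x$. Repeat until the graph is complete.
\end{proof}

\begin{lem}\label{lem:odd}
Every $b\in W\setminus\{1\}$ lies in a cactus subgroup $H$ such that $b$ has odd
exponent sum in some letter of $H$.
\end{lem}

\begin{proof}
Consider the based cacti in which $b$ labels a closed path at the base vertex that
crosses every edge. There is one with a single vertex, and each has at most $|b|$
vertices. Let $C$ be one with the largest number of vertices. Since $b\neq1$,
there is a cycle $Z$ in $C$. Let $e$ be the edge of $Z$ omitted by a spanning
tree. It suffices to show that the path labelled $b$ crosses $e$ an odd number of
times.

Suppose not. Form the double cover $\widetilde C$ from two copies of
$C\setminus e$, with the lifts of $e$ running between the copies. This is a
cactus. Indeed, if $e$ is a half-loop, then it lifts to a single separating edge.
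Otherwise a cycle through one lift of $e$ passes through both, and within each copy
it follows $Z\setminus e$, the only embedded path there between the ends of $e$.

The path labelled $b$ lifts to a closed path in $\widetilde C$. Its image is a
cactus that maps onto $C$. By maximality this map is bijective on vertices, and
hence it is an isomorphism. But then $Z$ lifts to a closed path, although it
crosses $e$ only once. This is a contradiction.
\end{proof}

\subsection{Admissible subgroups}

\begin{lem}\label{lem:admissible}
Let $W$ be a marked group.
\begin{enumerate}
\item\label{ad:cap} A finite intersection of admissible subgroups is admissible.
\item\label{ad:kill} Let $q:W\to W'$ be the quotient that kills some letters and
the squares of some others. Mark $W'$ by the surviving letters. If $N'\leq W'$ is
admissible, then so is $q^{-1}(N')$.
\item\label{ad:cactus} If $H$ is a cactus subgroup of $W$ and $M\leq H$ is
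admissible in $H$, then there is an admissible $N\leq W$ with $N\cap H\leq M$.
\item\label{ad:res} If $W$ has at least two letters, then every finite subset of
$W\setminus\{1\}$ is disjoint from some admissible subgroup.
\end{enumerate}
\end{lem}

\begin{proof}
Part \ref{ad:cap} holds because $\CC$ is closed under products. For
part~\ref{ad:kill}, the group $\Cb(W)$ preserves $\ker q$. This gives a
homomorphism $\Cb(W)\to\Cb(W')$ that sends $\Ad(w)$ to $\Ad(q(w))$, and we compose
it with the homomorphism defining $N'$.

For part~\ref{ad:cactus}, complete the cactus using Lemma~\ref{lem:complete} and
keep the same spanning tree. This gives a cactus subgroup $\widehat H$ of finite
index whose letters include those of $H$. By part~\ref{ad:kill}, the preimage of
$M$ under the retraction $\widehat H\to H$ is admissible in $\widehat H$, and it
meets $H$ in $M$. So we may assume that $H$ has finite index.

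The stabilizer of $H$ in $\Cb(W)$ has finite index, since $W$ has finitely many
subgroups of each index. A letter $h$ of $H$ is conjugate in $W$ to a power of a
letter of $W$, so $\Cb(W)$ preserves its $W$-conjugacy class. That class meets $H$
in at most $[W:H]$ conjugacy classes of $H$. Hence
\[
P\eqdf\{\alpha\in\Cb(W):\alpha(H)=H,\ \alpha|_H\in\Cb(H)\}
\]
has finite index $k$ in $\Cb(W)$. It contains $\Ad(H)$. Let
$\phi:\Cb(H)\to\Lambda$ define $M$, and put $\phi'(\alpha)\eqdf\phi(\alpha|_H)$ for
$\alpha\in P$. Inducing $\phi'$ gives a homomorphism
$\Phi:\Cb(W)\to\Lambda^k\rtimes\mathrm{Sym}(k)$ whose kernel is the normal core of
$\ker\phi'$. The target lies in $\CC$ by Fact~\ref{fact:class}. Take
$N\eqdf\ker(\Phi\circ\Ad)$.

For part~\ref{ad:res} it is enough to treat one element $w\neq1$. Since $W$ has
trivial center, $[w,x]\neq1$ for some letter $x$. Since $W$ is finitely generated
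and residually finite, some characteristic subgroup $K$ of finite index misses
$[w,x]$. The map $\Cb(W)\to\Aut(W/K)$ does not kill $\Ad(w)$.
\end{proof}

\subsection{Free pairs of commutators}

Until \S\ref{sec:proofs} we only consider marked groups $W$ that satisfy
\begin{equation}\label{eq:star}
W\text{ is torsion-free,}\quad\text{or}\quad\Aut(\F_2)\in\CC.\tag{$\star$}
\end{equation}
This condition passes to cactus subgroups, and to quotients that kill letters. We
will see in \S\ref{sec:proofs} that it always holds.

\begin{lem}\label{lem:pair}
Let $H=H_1*H_2*H_3$ be a marked group satisfying \eqref{eq:star}, where the
factors come from a partition of the letters. Let $b_i\in H_i\setminus\{1\}$. Then
$u\eqdf[b_1,b_3]$ and $v\eqdf[b_2,b_3]$ generate a free group of rank two modulo
some admissible subgroup of $H$.
\end{lem}

\begin{proof}
Call a pair of elements of a marked group \emph{visible} if it generates a free
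group of rank two modulo some admissible subgroup. By
Lemma~\ref{lem:admissible}, a pair is visible if it is visible in a cactus subgroup
that contains it, or if its image is visible in a quotient as in
Lemma~\ref{lem:admissible}(\ref{ad:kill}).

Apply Lemma~\ref{lem:odd} to each $b_i\in H_i$, and join the three cacti at their
base vertices. The result is a cactus over $H$, because the three alphabets are
disjoint. Pass to its cactus subgroup and kill all letters except the three
supplied by Lemma~\ref{lem:odd}. We are reduced to the case
\[
H=\langle x_1\rangle*\langle x_2\rangle*\langle x_3\rangle,\qquad
b_i=x_i^{k_i}\text{ with }k_i\text{ odd}.
\]

Suppose that $H$ is torsion-free. Take a segment labelled $b_3$, and attach loops
labelled $x_1$ and $x_2$ at both of its ends. This is a cactus, with letters $x_1$,
$x_2$, $b_3x_1b_3^{-1}$ and $b_3x_2b_3^{-1}$. Its subgroup contains $u$ and $v$.
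Killing the last two letters sends $u,v$ to $x_1^{k_1},x_2^{k_2}\in\F_2$. This pair
is visible, since the trivial subgroup of $\F_2$ is admissible.

Otherwise $\Aut(\F_2)\in\CC$. Kill the squares of the $x_i$, and let $W_3$ be the
resulting free product of three groups of order two. Its even words form a
subgroup $E$ that is freely generated by $x_1x_3$ and $x_2x_3$, and $u,v$ map to
the squares of these generators. The centralizer of $E$ is trivial, because
non-trivial elements of $W_3$ have cyclic centralizers. If $\alpha\in\Cb(W_3)$
fixes $E$ pointwise, then $g^{-1}\alpha(g)$ centralizes $E$ for all $g$, so
$\alpha$ is the identity. Thus $\Cb(W_3)$ embeds in $\Aut(E)$ and lies in $\CC$. So
the trivial subgroup of $W_3$ is admissible, and again the pair is visible.
\end{proof}

We will use free pairs through the following standard form of non-amenability. For
a measure $\mu$ on a group, $\mu g$ is its right translate by $g$.

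\begin{lem}\label{lem:paradox}
If $u,v$ generate a free subgroup of rank two in a group $Q$, then every finitely
supported positive measure $\mu$ on $Q$ satisfies
\[
\|\mu u-\mu\|_1+\|\mu v-\mu\|_1\geq2\|\mu\|_1.
\]
\end{lem}

\begin{proof}
Fix left coset representatives for $\langle u,v\rangle$. For
$s\in\{u^{\pm1},v^{\pm1}\}$, let $Q_s$ be the set of products of a representative
with a reduced word in $u,v$ that ends in $s$. These four sets are disjoint, and
$Q=Q_{u^{-1}}\sqcup Q_uu^{-1}$. Hence
\[
\|\mu\|_1\leq\mu(Q_{u^{-1}})+\mu(Q_u)+\tfrac12\|\mu u-\mu\|_1.
\]
Add the same inequality for $v$.
\end{proof}

\section{Sparse quotients}\label{sec:sparse}

In this section we prove Theorem~\ref{thm:sparse} under the assumption
\eqref{eq:star}.

\subsection{A key proposition}

Let $H=*_{a\in I}H_a$ be a marked group satisfying \eqref{eq:star}, where the
factors come from a partition of the letters and $I$ is finite. We call the
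elements of $I$ \emph{colors}, and we give the color $a$ to every non-trivial
element of $H_a$. Let $\Sigma$ be a finite subset of
$\bigcup_a(H_a\setminus\{1\})$ that is closed under inversion.

\begin{prop}[Key]\label{prop:key}
There is an admissible subgroup $M\leq H$ with the following property. Let
$D\geq16$. Let $Y$ be a non-empty finite set with partially defined \emph{moves}
$y\mapsto y\sigma$, for $\sigma\in\Sigma$, such that $(y\sigma)\sigma^{-1}=y$
whenever $y\sigma$ is defined. Suppose that
\begin{description}
\item[K1] at each $y$ at most $D$ moves are defined, and no two of them have the
same color;
\item[K2] at least $D|Y|/2$ moves are defined in total;
\item[K3] if a sequence of moves $\sigma_1,\ldots,\sigma_k$ leads from a point back
to itself, then $\sigma_1\cdots\sigma_k\in M$.
\end{description}
Then $D\leq2^{31}\log(|\Sigma|+1)$.
\end{prop}

\begin{proof}
Let $\tau$ be a set of three colors. By Lemma~\ref{lem:pair} and
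Lemma~\ref{lem:admissible}(\ref{ad:cap},\ref{ad:kill}), there is an admissible
$M_\tau\leq H$ with two properties. It contains $H_a$ for all $a\notin\tau$. Also,
whenever $\sigma_1,\sigma_2,\sigma_3\in\Sigma$ have the three colors of $\tau$, in
any order, the commutators $[\sigma_1,\sigma_3]$ and $[\sigma_2,\sigma_3]$ generate
a free group of rank two in $H/M_\tau$. Let $M\eqdf\bigcap_\tau M_\tau$.

Let $Y$ be as in the statement, and suppose that $D>2^{31}\log(|\Sigma|+1)$.

\emph{Contracting some of the colors.} For $y\in Y$, let $\nu_y$ be the probability
measure on $\Sigma\sqcup\{*\}$ that gives mass $1/D$ to each move defined at $y$,
and the remaining mass to $*$. For $J\subset I$, the \emph{$J$-classes} are the
connected components of $Y$ under the moves with colors in $J$. Let $\nu_y^J$ be
the average of $\nu_{y'}$ over the $J$-class of $y$, and put
\[
h(J)\eqdf\frac1{|Y|}\sum_{y\in Y}\Ent(\nu_y^J)\in[0,\log(|\Sigma|+1)],
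\]
where $\Ent$ is Shannon entropy. The average of $\nu^J$ over a $(J\cup\{a\})$-class
is $\nu^{J\cup\{a\}}$. So $h(J\cup\{a\})-h(J)$ is the mean over $y$ of the relative
entropy of $\nu_y^J$ with respect to $\nu_y^{J\cup\{a\}}$. Pinsker's inequality
gives
\begin{equation}\label{eq:pinsker}
\sum_{y\in Y}\big\|\nu_y^J-\nu_y^{J\cup\{a\}}\big\|_1^2
\leq2|Y|\big(h(J\cup\{a\})-h(J)\big).
\end{equation}

Let $d_a$ be the proportion of points at which a move of color $a$ is defined, so
that $D/2\leq\sum_ad_a\leq D$. Fix a set $J$ that maximizes
\[
h(J)-2^{-29}\sum_{a\in J}d_a.
\]
Comparison with the empty set gives
$\sum_{a\in J}d_a\leq2^{29}\log(|\Sigma|+1)<D/4$. Therefore
\begin{equation}\label{eq:many}
\sum_{a\notin J}d_a\geq D/4.
\end{equation}
For $a\notin J$, comparison with $J\cup\{a\}$ gives
$h(J\cup\{a\})-h(J)\leq2^{-29}d_a$. The two ends of a move of color $a$ have the
same measure $\nu^{J\cup\{a\}}$. By \textbf{K1}, each point is the start of at most
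one such move and the end of at most one. So \eqref{eq:pinsker} implies
\[
\sum_{(y,\sigma)\text{ of color }a}\|\nu_y^J-\nu_{y\sigma}^J\|_1^2
\leq4\sum_{y\in Y}\big\|\nu_y^J-\nu_y^{J\cup\{a\}}\big\|_1^2\leq2^{-26}d_a|Y|.
\]
The sum on the left has $d_a|Y|$ terms. Applying Cauchy--Schwarz and summing over
$a\notin J$, we get
\begin{equation}\label{eq:smooth}
\sum_{(y,\sigma)\text{ of color not in }J}\|\nu_y^J-\nu_{y\sigma}^J\|_1
\leq2^{-13}D|Y|.
\end{equation}

\emph{Almost invariant measures.} Let $p_y(\sigma)\eqdf D\nu_y^J(\sigma)$. This is
the proportion of the $J$-class of $y$ on which $\sigma$ is defined, and
$\sum_\sigma p_y(\sigma)\leq D$. Let $\mathcal T$ be the set of triples
$t=(\sigma_1,\sigma_2,\sigma_3)\in\Sigma^3$ with three distinct colors, none of
them in $J$.

For each set $\tau$ of three colors outside $J$, condition \textbf{K3} lets us
choose a map $\pi_\tau:Y\to H/M_\tau$ with $\pi_\tau(y\sigma)=\pi_\tau(y)\sigma$ for
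every move. It is constant on $J$-classes, since $M_\tau$ contains $H_a$ for
$a\in J$. For $t\in\mathcal T$ with set of colors $\tau$, define a measure on
$H/M_\tau$ by
\[
\mu_t\eqdf\sum_{y\in Y}p_y(\sigma_1)p_y(\sigma_2)p_y(\sigma_3)\,\delta_{\pi_\tau(y)}
=\sum_{y\,:\,y\sigma_1\text{ defined}}p_y(\sigma_2)p_y(\sigma_3)\,\delta_{\pi_\tau(y)}.
\]
The two expressions agree because $p_y$ and $\pi_\tau(y)$ depend only on the
$J$-class of $y$. Let $t^{(i)}$ be the triple obtained from $t$ by inverting
$\sigma_i$. The map $y\mapsto y\sigma_1$ is a bijection from the domain of
$\sigma_1$ to that of $\sigma_1^{-1}$. Hence
\[
\|\mu_t\sigma_1-\mu_{t^{(1)}}\|_1\leq\sum_{y\,:\,y\sigma_1\text{ defined}}
\big|p_y(\sigma_2)p_y(\sigma_3)-p_{y\sigma_1}(\sigma_2)p_{y\sigma_1}(\sigma_3)\big|.
\]
For fixed $y$ and $\sigma_1$, the sum of the last absolute value over all
$\sigma_2,\sigma_3$ is at most $2D^2\|\nu_y^J-\nu_{y\sigma_1}^J\|_1$. By
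\eqref{eq:smooth} and symmetry,
\begin{equation}\label{eq:defect}
\sum_{t\in\mathcal T}\|\mu_t\sigma_i-\mu_{t^{(i)}}\|_1\leq2^{-12}D^3|Y|,
\qquad i=1,2,3.
\end{equation}

Translating $\mu_t$ successively by $\sigma_1,\sigma_3,\sigma_1^{-1},\sigma_3^{-1}$
corresponds to inverting the entries in positions $1,3,1,3$, which brings us back to
$t$. Each inversion is a bijection of $\mathcal T$. Four uses of \eqref{eq:defect}
therefore give
\[
\sum_{t\in\mathcal T}\big\|\mu_t[\sigma_1,\sigma_3]-\mu_t\big\|_1\leq2^{-10}D^3|Y|,
\]
and the same bound holds for $[\sigma_2,\sigma_3]$. By Lemma~\ref{lem:paradox},
\begin{equation}\label{eq:upper}
\sum_{t\in\mathcal T}\|\mu_t\|_1\leq2^{-10}D^3|Y|.
\end{equation}

\emph{The total mass.} Let $s_y$ be the sum of $p_y(\sigma)$ over all $\sigma$ with
color outside $J$. By \eqref{eq:many}, the mean of $s_y$ is at least $D/4$. By
\textbf{K1}, each color contributes at most $1$ to $s_y$. Using convexity and
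$D\geq16$, we find
\[
\sum_{t\in\mathcal T}\|\mu_t\|_1\geq\sum_{y\in Y}\max(s_y-2,0)^3
\geq(D/4-2)^3|Y|\geq2^{-9}D^3|Y|.
\]
This contradicts \eqref{eq:upper}.
\end{proof}

\subsection{Thick graphs}

Let $\eta>0$. A finite simple graph is \emph{$\eta$-thick} if every set $T$ of
vertices meets at least $(1+\eta)|T|$ edges. In such a graph every vertex has degree
at least two.

\begin{lem}\label{lem:thick}
\begin{enumerate}
\item\label{th:find} A finite simple graph with $|E|-(1+\eta)|V|=\theta>0$ has an
$\eta$-thick subgraph with at least $\theta$ edges.
\item\label{th:grow} In an $\eta$-thick graph of girth greater than $2R$, every ball
of radius $R$ has at least $(1+\eta)^R$ vertices.
\end{enumerate}
\end{lem}

\begin{proof}
For part~\ref{th:find}, take a subgraph that maximizes $|E|-(1+\eta)|V|$. Deleting a
set of vertices cannot increase this quantity, so the subgraph is $\eta$-thick. For
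part~\ref{th:grow}, let $k<R$. The edges that meet a ball of radius $k$ form a tree,
whose vertex set is the ball of radius $k+1$. So each ball is at least $1+\eta$
times as large as the previous one.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sparse}}

We may assume that $\e\leq1$.

\textbf{Step 1: constants.} Let $\kappa\eqdf|S|+1$. Labelled graphs have degrees
less than $\kappa$, and there are at most $\kappa^k$ words of length at most $k$. Put
\[
\eta\eqdf\e/8,\qquad m\eqdf\lceil4\kappa/\e\rceil,\qquad
\delta_0\eqdf(m+1)^{-1}\kappa^{-m}.
\]
Choose an integer $t_0$ with $(1+2\eta)^{t_0}\delta_0>1$, and put
\[
r\eqdf t_0+m,\quad\beta\eqdf\eta\delta_0\kappa^{-2r-1},\quad
L\eqdf\max(r,\lceil2/\beta\rceil),\quad
\delta\eqdf\frac{\beta}{2(m+1)\kappa^{2L}}.
\]
For an integer $D\geq16$, let $R$ and $R'$ be the least positive integers with
\begin{equation}\label{eq:radii}
(1+\eta)^R\geq2D/\delta,\qquad(1+\eta)^{R'}\geq2\kappa^{2R}/\delta.
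\end{equation}
Both are $O(\log D)$ as $D\to\infty$. So we can fix $D$ such that
\begin{equation}\label{eq:D}
D>2^{31}\log(\kappa^{2R+2R'}+1).
\end{equation}

\textbf{Step 2: the choice of $N$.} For each reduced word $w$ of length $m$, use
Lemma~\ref{lem:complete} to complete the segment labelled $w$ to a cactus $C_w$ with
$m+1$ vertices. A \emph{datum} is a tuple $(w,e,v,g)$ as follows. The edge $e$ is
one of the $m$ edges of the segment in $C=C_w$, and $v$ is a vertex of $C$. The word
$g$ is reduced, has length at most $2L$, and labels a path from $v$ that crosses $e$.
There are finitely many data.

Fix a datum. Let $I$ be the set of reduced words of length at most $2R$ that label
closed paths at $v$ in $C\setminus e$. Let $\Sigma\subset W$ be the set of elements
\begin{equation}\label{eq:sigma}
agbg^{-1}a^{-1},
\end{equation}
where $a\in I$, and $b$ is a non-empty reduced word of length at most $2R'$ that
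labels a closed path at $vg$ in $C\setminus e$. Then $\Sigma$ is closed under
inversion, $|I|\leq\kappa^{2R}$, and $|\Sigma|\leq\kappa^{2R+2R'}$.

\emph{Claim. There is a cactus subgroup $H=*_{a\in I}H_a$ of $W$, where the factors
come from a partition of the letters, such that the element \eqref{eq:sigma} lies
in $H_a\setminus\{1\}$.}

\emph{Proof of the Claim.} Write $g=g_1g_2$, where the path labelled $g_1$ from $v$
ends with the last crossing of $e$. Let $C'$ be the component of $C\setminus e$
containing $v'\eqdf vg_1$. For $a\in I$, let $p_a$ be the reduced form of $ag_1$.
The path labelled $a$ avoids $e$, so the reduction cancels no crossing of $e$. Hence
the paths labelled $p_a$ from $v$ all cross $e$ the same number of times, and all
end by crossing $e$ into $v'$. The words $p_a$ are distinct, and it follows that none
is a prefix of another.

Take the subtree of the Cayley tree of $W$ spanned by $1$ and the $p_a$. Each $p_a$
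is a leaf. Glue a copy of $C'$ to this leaf at the vertex $v'$. The dart of the tree
at $p_a$ has the same label as a dart of $e$ at $v'$, so no dart of $C'$ at $v'$ has
that label. The result is thus a labelled graph. It is a cactus, since each cycle
lies in a copy of $C'$. Its cactus subgroup at the vertex $1$ is the free product of
the groups $H_a\eqdf p_a\pi_1(C',v')p_a^{-1}$. Finally, \eqref{eq:sigma} equals
$p_a(g_2bg_2^{-1})p_a^{-1}$, and $g_2bg_2^{-1}$ is a non-trivial element of
$\pi_1(C',v')$. \emph{This proves the Claim.}

Let $M\leq H$ be the subgroup that Proposition~\ref{prop:key} gives for $\Sigma$. By
Lemma~\ref{lem:admissible} there is one admissible $N\leq W$ that contains no
non-trivial element of length at most $\ell$ and satisfies
\begin{equation}\label{eq:N}
N\cap H\leq M\qquad\text{for every datum.}
\end{equation}
We show that $N$ has the required property.

Suppose instead that a finite subgraph $A_0$ of the Cayley graph of $W/N$ has more
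than $(1+\e)|A_0|$ edges. Choose a normal subgroup $K\leq W$ of finite index that
acts trivially on every $C_w$ and has no non-trivial element of length at most
$\max(L,2R,2R')$. The labelled graph $A_0\times W/K$, with diagonal moves, has the
same ratio of edges to vertices as $A_0$. By Lemma~\ref{lem:thick}(\ref{th:find}) it
has a non-empty $\e$-thick subgraph $A$. The label of every closed path in $A$ lies
in $N\cap K$. In particular, the girth of $A$ exceeds $\max(L,2R,2R')$.

\textbf{Step 3: a thick subgraph that avoids an edge.} For each $w$ and each vertex
$c$ of $C_w$, the rule $(x,k)\mapsto ck$ defines a morphism $f_{w,c}:A\to C_w$. Every
vertex of $A$ starts a reduced path of length $m$. If its label is $w$, then for some
$c$ the morphism $f_{w,c}$ carries this path onto the segment in $C_w$. By the
pigeonhole principle we can fix $C=C_w$ and $f=f_{w,c}$ such that this happens for a
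set $U_0$ of at least $\delta_0|A|$ starting vertices.

Let $U_t$ be the set of vertices within distance $t$ of $U_0$. By the choice of
$t_0$, there is $t<t_0$ with $|U_{t+1}|\leq(1+2\eta)|U_t|$. Since $A$ is $\e$-thick,
the number of edges spanned by $U_{t+1}$ is at least
\[
(1+8\eta)|U_t|\geq(1+4\eta)|U_{t+1}|.
\]
This number is also at most $\kappa|U_{t+1}|$. So the segment has an edge $e$ over
which at most $\kappa|U_{t+1}|/m\leq2\eta|U_{t+1}|$ of these edges lie. Delete them
and apply Lemma~\ref{lem:thick}(\ref{th:find}). We obtain an $\eta$-thick subgraph
$B\subset A$ with at least $\eta|U_{t+1}|$ edges, so that:
\begin{itemize}
\item no edge of $B$ lies over $e$;
\item $|B|\geq\eta\delta_0|A|/\kappa$;
\item every vertex of $B$ starts a reduced path in $A$, of length at most $r$, that
crosses an edge over $e$.
\end{itemize}
For the last point, note that $B$ lies within distance $t_0$ of $U_0$, and take a
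shortest path that crosses an edge over $e$.

\textbf{Step 4: paths that leave $B$ and return.} Call a vertex $x$ of $B$
\emph{linked} if some reduced path in $A$ of length at most $2L$ starts at $x$,
crosses an edge over $e$, and ends in $B$. We show that there are at least
$\beta|A|/2$ linked vertices.

Choose a maximal set $B_1$ of vertices of $B$ whose mutual distances in $A$ exceed
$2r$. Then $|B_1|\geq\kappa^{-2r}|B|\geq\beta|A|$. From each $x\in B_1$, draw a
reduced path $\gamma_x$ of length $L$ that crosses an edge over $e$ within its first
$r$ steps. This is possible because all degrees in $A$ are at least two. By the girth
bound, $\gamma_x$ has $L+1$ distinct vertices.

Suppose that $\gamma_x$ and $\gamma_{x'}$ meet, with $x\neq x'$. Then an initial
segment of $\gamma_x$, followed by a reversed initial segment of $\gamma_{x'}$, is a
reduced path from $x$ to $x'$ of length at most $2L$. Its length exceeds $2r$, so one
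of the two segments is longer than $r$ and crosses an edge over $e$. Thus $x$ and $x'$
are linked. It follows that the paths $\gamma_x$ of the unlinked $x\in B_1$ are
disjoint. There are therefore at most $|A|/(L+1)\leq\beta|A|/2$ such $x$, as required.

Now apply the pigeonhole principle to the image in $C$ of a linked vertex and the
label of its path. We obtain a datum $(w,e,v,g)$ and a set $U$ of vertices of $B$ with
\begin{equation}\label{eq:U}
|U|\geq\delta|A|,\qquad f(x)=v\ \text{ and }\ xg\in B\quad\text{for all }x\in U.
\end{equation}
From now on $I$, $\Sigma$, $H$ and $M$ refer to this datum.

\textbf{Step 5: a graph of large degree.} In this step, distances and balls are taken
in $B$. Let $Y$ be the set of $y\in U$ that have at least $D$ points of $U$ within
distance $2R$. A ball of radius $R$ contains fewer than $D$ points of $U\setminus Y$.
Count the pairs consisting of a point of $U\setminus Y$ and a vertex within distance
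$R$ of it. Lemma~\ref{lem:thick}(\ref{th:grow}) gives
\[
|U\setminus Y|(1+\eta)^R\leq D|A|.
\]
By \eqref{eq:radii} and \eqref{eq:U}, we get $|Y|\geq\delta|A|/2$.

For each $y\in Y$, choose $D$ distinct reduced words $a$ of length at most $2R$ that
label paths in $B$ from $y$ to points of $U$. These words lie in $I$, because the
paths map to closed paths at $v$ in $C\setminus e$. Let $Y_a$ be the set of $y$ for
which $a$ was chosen. The map $y\mapsto yag$ is an injection from $Y_a$ to the
vertices of $B$ over $vg$.

For each $a$, choose a maximal family of disjoint pairs $\{y,y'\}\subset Y_a$ such
that $yag$ and $y'ag$ are distinct and within distance $2R'$. For each pair choose a
geodesic in $B$ from $yag$ to $y'ag$, and let $b$ be its label. Then
$\sigma\eqdf agbg^{-1}a^{-1}$ lies in $\Sigma$ and has color $a$. We define the moves
$y\sigma\eqdf y'$ and $y'\sigma^{-1}\eqdf y$, and we define no others.

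Condition \textbf{K1} of Proposition~\ref{prop:key} holds by construction. For
\textbf{K2}, note that the unpaired $y\in Y_a$ give disjoint balls of radius $R'$ around
the points $yag$. So the number of unpaired $(y,a)$ is at most
\[
|I|\,|A|(1+\eta)^{-R'}\leq\delta|A|/2\leq|Y|,
\]
by \eqref{eq:radii}. Hence at least $(D-1)|Y|$ moves are defined. For \textbf{K3}, each
move $\sigma$ is realized by a path in $A$ whose label represents $\sigma$. A closed
sequence of moves thus gives a closed path in $A$, and its product lies in $N\cap H$.
By \eqref{eq:N} it lies in $M$.

Proposition~\ref{prop:key} now gives $D\leq2^{31}\log(|\Sigma|+1)$, which contradicts
\eqref{eq:D}. This proves Theorem~\ref{thm:sparse} under \eqref{eq:star}.\qed

\section{Two strong limits}\label{sec:limits}

Throughout this section $W$ is a marked group with at least two letters that
satisfies \eqref{eq:star}. For $k\geq1$, let $N_k$ be the subgroup given by
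Theorem~\ref{thm:sparse} with $\e=1/(2k)$ and $\ell=2k+1$. Let
$\phi_k:\Cb(W)\to\Lambda_k$ be a homomorphism defining it, with $\Lambda_k\in\CC$.

\subsection{First strong limit}

\begin{prop}\label{prop:first}
For every $z=\sum_wz_ww\in\C[W]$,
\[
\|\lambda_{W/N_k}(z)\|\leq\|\lambda_W(z)\|+\frac1{k+1}\sum_w|w|\,|z_w|.
\]
\end{prop}

\begin{proof}
We work with right regular representations, which are equivalent to the left ones. So
$z$ acts on $\ell^2(W/N_k)$ by $(z\xi)(x)=\sum_wz_w\xi(xw)$. Let $\xi,\xi'$ be finitely
supported unit vectors. Let $A$ be a finite subgraph of the Cayley graph that contains
both supports, and every path that starts in the support of $\xi'$ and is labelled by a
word in the support of $z$.

Every non-empty subgraph $A'$ of $A$ satisfies
\[
k|E(A')|\leq(k+1)(|A'|-1).
\]
This is clear if $A'$ is a forest. Otherwise $|A'|\geq2k+2$ by the girth bound, and
then $k|E(A')|\leq(k+\frac12)|A'|\leq(k+1)(|A'|-1)$.

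The theorem of Nash-Williams \cite{NW} says that the edges of a finite loopless
multigraph can be partitioned into $j$ forests if every non-empty set $T$ of vertices
spans at most $j(|T|-1)$ edges. Apply it with $j=k+1$, after replacing each edge of $A$
by $k$ parallel copies. We obtain spanning forests $T_0,\ldots,T_k$ of $A$ such that
each edge of $A$ belongs to exactly $k$ of them.

Define $z_i$ on $\ell^2(V(A))$ by the same formula as $z$, but keeping only the terms in
which the path labelled $w$ from $x$ lies in $T_i$. Each component of $T_i$ lifts
isomorphically to a subtree of the Cayley tree of $W$. On this component, $z_i$ is a
compression of the action of $z$ on $\ell^2(W)$. Hence $\|z_i\|\leq\|\lambda_W(z)\|$. A
path of length $|w|$ in $A$ lies in all but at most $|w|$ of the forests. Therefore
\[
\Big|\langle z\xi,\xi'\rangle-\frac1{k+1}\sum_{i=0}^k\langle z_i\xi,\xi'\rangle\Big|
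\leq\sum_w\frac{|w|\,|z_w|}{k+1}\sum_x|\xi(xw)|\,|\xi'(x)|
\leq\sum_w\frac{|w|\,|z_w|}{k+1}.
\]
Taking the supremum over $\xi$ and $\xi'$ proves the proposition.
\end{proof}

\subsection{Second strong limit}

Let $G$ be as in Theorem~\ref{thm:extension}, and put $Q\eqdf G/W$. Conjugation gives a
homomorphism $\alpha:G\to\Cb(W)$ that extends $\Ad$. Define
\[
\psi_k:G\to\Lambda_k\times Q,\qquad\psi_k(g)\eqdf(\phi_k(\alpha(g)),gW).
\]
The kernel of $\psi_k$ is $N_k$. The upper bound in the next proposition is a version
of \cite[Prop.~2.3]{GKM}.

\begin{prop}\label{prop:second}
If $Q$ is exact, then for every $z\in\C[G]$,
\[
\lim_{k\to\infty}\|\lambda_{\Lambda_k\times Q}(\psi_k(z))\|=\|\lambda_G(z)\|.
\]
\end{prop}

\begin{proof}
Let $\pi_k\eqdf\lambda_{\Lambda_k}\circ\phi_k\circ\alpha$, so that
$\lambda_{\Lambda_k\times Q}\circ\psi_k=\pi_k\otimes\lambda_Q$. Fix a free ultrafilter
$\mathcal F$ on the positive integers. Let $\mathcal A$ be the $C^*$-algebra of bounded
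sequences of operators on the spaces $\ell^2(\Lambda_k)$, and let $\mathcal J$ be the
ideal of sequences that tend to zero along $\mathcal F$. The $\pi_k$ define a unitary
representation $\pi$ of $G$ in $\mathcal A/\mathcal J$, which we realize faithfully on a
Hilbert space.

The restriction of $\pi_k$ to $W$ is a multiple of $\lambda_{W/N_k}$. By
Proposition~\ref{prop:first}, $\pi|_W$ is weakly contained in $\lambda_W$. By continuity
of induction, $\pi\otimes\lambda_Q\cong\Ind_W^G(\pi|_W)$ is weakly contained in
$\Ind_W^G\lambda_W\cong\lambda_G$.

On $\mathcal A\otimes_{\min}C^*_\red(Q)$, the limit along $\mathcal F$ of the norms of
the coordinates is a $C^*$-seminorm that vanishes on
$\mathcal J\otimes_{\min}C^*_\red(Q)$. By exactness, the quotient by this ideal is
$(\mathcal A/\mathcal J)\otimes_{\min}C^*_\red(Q)$. Hence
\[
\lim_{k\to\mathcal F}\|(\pi_k\otimes\lambda_Q)(z)\|\leq\|(\pi\otimes\lambda_Q)(z)\|
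\leq\|\lambda_G(z)\|.
\]
As $\mathcal F$ was arbitrary, this bounds the limit superior.

For the lower bound, note that each $g\neq1$ lies outside $N_k$ for all large $k$. So for
fixed $p$ and large $k$, the elements $(z^*z)^p$ and $\psi_k((z^*z)^p)$ have the same
coefficient at the identity. The $2p$-th root of this coefficient is a lower bound for
$\|\lambda_{\Lambda_k\times Q}(\psi_k(z))\|$, and it tends to $\|\lambda_G(z)\|$ as
$p\to\infty$.
\end{proof}

\section{Proof of Theorems \ref{thm:braid} and \ref{thm:extension}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:extension} under \eqref{eq:star}]
The group $G$ is exact by Fact~\ref{fact:class}. Enumerate the non-trivial elements
$g_1,g_2,\ldots$ of $G$, and the elements $z_1,z_2,\ldots$ of $\C[G]$ whose coefficients
have rational real and imaginary parts. The group $\Lambda_k\times Q$ lies in $\CC$. So it
has a unitary representation $\theta_k$ with finite image such that, for all $j\leq k$,
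\[
\big|\,\|\theta_k(\psi_k(z_j))\|-\|\lambda_{\Lambda_k\times Q}(\psi_k(z_j))\|\,\big|<1/k,
\]
and the normalized trace of $\theta_k(\psi_k(g_j))$ has modulus less than $1/k$ unless
$g_j\in N_k$.

Put $\rho_k\eqdf\theta_k\circ\psi_k$. Proposition~\ref{prop:second} gives
$\|\rho_k(z_j)\|\to\|\lambda_G(z_j)\|$ for every $j$. All these norms are bounded by the
$\ell^1$-norm, so the convergence extends to all of $\C[G]$. The traces converge because
each $g_j$ is eventually outside $N_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:braid}]
We have $\PBr_1=1$ and $\PBr_2\cong\Z$. For $n\geq3$, forgetting a strand gives
\[
\PBr_n\cong\F_{n-1}\rtimes\PBr_{n-1}.
\]
Here $\F_{n-1}$ is generated by loops of the forgotten strand around the others, and
$\PBr_{n-1}$ sends each generator to a conjugate of itself \cite[Ch.~9]{FM}. Free groups
satisfy \eqref{eq:star}. So by induction $\PBr_n\in\CC$ for all $n$. Since $\PBr_n$ has
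finite index in $\Br_n$, also $\Br_n\in\CC$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:extension} and \ref{thm:sparse} in general]
For $n\geq3$, the groups $\Br_n$ and $\PBr_n$ have the same infinite cyclic center $Z_n$,
and
\begin{equation}\label{eq:center}
\PBr_n\cong Z_n\times\PBr_n/Z_n;
\end{equation}
see \cite[Ch.~9]{FM}. Hence $\PBr_4/Z_4$ and its finite index supergroup $\Br_4/Z_4$ lie
in $\CC$. By Dyer, Formanek and Grossman \cite{DFG}, the group $\Br_4/Z_4$ is isomorphic
to a subgroup of index two in $\Aut(\F_2)$. So $\Aut(\F_2)\in\CC$. Every marked group
therefore satisfies \eqref{eq:star}, and the proofs already given apply to it.
\end{proof}

\section{Proof of Corollary \ref{cor:types}}

We use Fact~\ref{fact:class} without further mention.

\emph{Type \ref{it:mcg}.} We have just dealt with $\Aut(\F_2)$. The mapping class group
of a sphere with at most three punctures is finite. For $n\geq3$, the pure mapping class
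group of a sphere with $n+1$ punctures is $\PBr_n/Z_n$, which lies in $\CC$ by
\eqref{eq:center}. By the Birman--Hilden theorem \cite[Ch.~9]{FM}, the mapping class
group of the closed surface of genus two, modulo the hyperelliptic involution, is the
mapping class group of a sphere with six punctures. The involution acts by $-1$ on first
homology. So the finite index subgroup that acts trivially on homology modulo $3$ embeds
in the latter group.

\emph{Type \ref{it:arr}.} Such a group is an iterated semidirect product of finitely
generated free groups, and at each stage the action is by pure braid automorphisms
\cite{Cohen}. Apply Theorem~\ref{thm:extension} repeatedly. A stage of rank one is a
direct product with $\Z$.

\emph{Type \ref{it:artin}.} The Artin group of type $I_2(m)$ is virtually a product of
$\Z$ with a free group. The one of type $H_3$ embeds in the one of type $D_6$ by Crisp
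\cite{Crisp}. For the rest we use Allcock's description \cite{All}. The Artin groups of
types $A$, $B$, $\widetilde A$ and $\widetilde C$ embed in braid groups of the plane with
at most two punctures, and hence in classical braid groups. Those of types $D_n$ and
$\widetilde B_n$ embed in the orbifold braid group on $n$ strands of the plane with one
cone point of order two and $k$ punctures, where $k=0$ and $k=1$ respectively. It remains
to treat the pure subgroup $O$ of this orbifold braid group.

Regard the cone point and the punctures as $k+1$ extra strands. Let $\Gamma$ be the kernel
of the map $\PBr_{n+k+1}\to\PBr_{k+1}$ that remembers only these. Then $O$ is the quotient
of $\Gamma$ by the normal closure of $x_1^2,\ldots,x_n^2$, where $x_i$ is a loop of the
$i$-th strand around the cone point. If $k=0$, then $\Gamma=\PBr_{n+1}$. If $k=1$, then
$\PBr_{n+2}=\Gamma\times Z_{n+2}$, because the full twist maps to a generator of $\PBr_2$.
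In both cases $O$ is a direct factor of
\[
G\eqdf\PBr_{n+k+1}/\langle\!\langle x_1^2,\ldots,x_n^2\rangle\!\rangle.
\]
Forgetting the strand of the cone point gives
$\PBr_{n+k+1}\cong\F_{n+k}\rtimes\PBr_{n+k}$. Up to conjugacy, the $x_i$ are $n$ of the
standard generators of $\F_{n+k}$. The normal closure of their squares in $\F_{n+k}$ is
preserved by $\PBr_{n+k}$. Hence $G\cong W\rtimes\PBr_{n+k}$, where $W$ has $n$ letters of
order two and $k$ of infinite order, and the action is through $\Cb(W)$. By
Theorem~\ref{thm:extension}, $G\in\CC$, and so $O\in\CC$.\qed

\end{document}
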